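# The McKay correspondence for the BCOV invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fu and Zhang proved that birational Calabi–Yau manifolds have the same BCOV invariant. We extend this to Calabi–Yau orbifolds of any dimension and with any stabilizers. We define an orbifold BCOV invariant by analytic torsion and compute its difference from the Fu–Zhang invariant of the coarse space. The difference consists of explicit Gamma values and a topological combination of logarithms of primes. This proves Yoshikawa's crepant resolution conjecture in its deformation-theoretic form and answers a problem of Dai and Yoshikawa.

## 1. Introduction

### Known results

The logarithmic BCOV invariant $\tau$ of a Calabi–Yau manifold was constructed in [FLY, EFM1]. Using Zhang's blow-up formula [Z], Fu and Zhang [FZ] proved that it is a birational invariant. They extended $\tau$ to klt Calabi–Yau varieties through resolutions, and proved birational invariance for canonical singularities. They left open the comparison with the analytic torsion of an orbifold.

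Yoshikawa [Y] defined an analytic invariant for three-dimensional Calabi–Yau orbifolds with abelian stabilizers. He conjectured that it agrees with the invariant of a crepant resolution, up to a constant depending only on the topological type [Y, Conjecture 8.9]. He proved this for Borcea–Voisin threefolds, with an undetermined constant depending on the deformation type. Imaike [Im] proved a similar comparison for certain fourfolds. Dai and Yoshikawa asked whether the orbifold invariant is birational, and noted that its equality with the Fu–Zhang invariant was open [DY, Problem 9.10].

### Definitions

An *orbifold* $M$ is a smooth proper Deligne–Mumford stack over $\mathbb C$ with projective coarse space $|M|$. It carries Kähler metrics. The inertia stack $IM$ parametrizes pairs $(x,g)$ with $g\in\operatorname{Aut}x$. The stack $I^2M=I(IM)$ parametrizes triples $(x,g,h)$ with $gh=hg$.

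Integrals are stack integrals, and $e$ denotes the top Chern form of the tangent bundle of the domain of integration. Thus $\int_{IM}e=\chi(|M|)$.

Let $M$ be connected of dimension $m$, with Kähler form $\omega=\frac{i}{2\pi}\sum h_{\alpha\bar\beta}dz_\alpha\wedge d\bar z_\beta$. Pointwise norms come from $(h_{\alpha\bar\beta})$, and the volume form is $\omega^m/m!$. Let $\zeta_{p,q}$ be the zeta function of $(\bar\partial+\bar\partial^*)^2$ on $(p,q)$-forms. Let $G_k$ be the $L^2$ Gram determinant of $(2\pi)^{k/2}$ times a basis of $H^k(|M|,\mathbb Z)/\text{torsion}$. Put
$$b(M)=-\sum_{p,q}(-1)^{p+q}pq\,\zeta_{p,q}'(0)+\frac12\sum_k(-1)^k(k-m)\log G_k .$$
For disconnected $M$, sum over the components. We will sometimes use other bases of $H^k(M,\mathbb Q)$.

A *Calabi–Yau orbifold* is a connected orbifold $\mathcal X$ with generically trivial stabilizers and a nowhere vanishing section $\gamma$ of some $K_{\mathcal X}^d$, $d>0$. Put $n=\dim\mathcal X$ and normalize $\gamma$ by $\int|\gamma|^{2/d}\omega^n/n!=1$. Define
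$$\tau^{\rm orb}(\mathcal X)=b(I\mathcal X)-\frac1{12}\int_{I^2\mathcal X}e\,\log|\gamma|^{2/d}.$$

On a component $M\subset I\mathcal X$, write the nontrivial eigenvalues of $g$ on $T\mathcal X$ as $e^{2\pi i\theta_j}$ with $0<\theta_j<1$. Put
$$\mathsf G(\mathcal X)=\sum_{M\subset I\mathcal X}\chi(|M|)\Big(\sum_j\big(\tfrac12-\theta_j\big)\Big)\log\prod_j\frac{\Gamma(\theta_j)}{\Gamma(1-\theta_j)} .$$
Let $\mathscr L$ be the $\mathbb Q$-span of the logarithms of the primes.

The coarse space of $\mathcal X$ with its branch divisor is a *klt Calabi–Yau pair* $(X,\Delta)$, that is, a projective klt pair with $K_X+\Delta\sim_{\mathbb Q}0$. A birational map of such pairs is *crepant* if it identifies the trivializing pluricanonical forms up to a scalar. This is automatic when the boundaries vanish and the singularities are canonical.

### New results

**Theorem A.** *The Fu–Zhang invariant extends to an invariant $\tau(X,\Delta)$ of klt Calabi–Yau pairs, preserved by crepant birational maps. For every Calabi–Yau orbifold $\mathcal X$, the number $\tau^{\rm orb}(\mathcal X)$ is independent of the metric, and*
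$$\boxed{\ \tau(X,\Delta)=\tau^{\rm orb}(\mathcal X)+\mathsf G(\mathcal X)+\rho(\mathcal X).\ }$$
*Here $\rho(\mathcal X)\in\mathscr L$ is given by (7.1), in terms of Chern numbers and lattice indices of any destackification of $\mathcal X$. Both $\mathsf G$ and $\rho$ vanish for manifolds. Both are constant in smooth proper families over a smooth connected variety.*

Thus $\tau^{\rm orb}+\mathsf G+\rho$ is a crepant birational invariant of Calabi–Yau orbifolds. Theorem A contains Theorems A and B of [FZ].

**Corollary B.** *Let $\Delta=0$ and let $\tilde X\to X$ be a projective crepant resolution. Then $\tau(\tilde X)-\tau^{\rm orb}(\mathcal X)=\mathsf G(\mathcal X)+\rho(\mathcal X)$. This number depends only on the deformation type of $\mathcal X$.*

Consider an abelian Calabi–Yau threefold orbifold with a Ricci-flat metric. By Poincaré duality, $\exp\tau^{\rm orb}$ and Yoshikawa's invariant differ only in normalizations of metrics and lattices. Their ratio is a deformation invariant with logarithm in $\mathscr L+\mathbb Q\log\pi$.

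So Corollary B proves Yoshikawa's conjecture, and its analogue in all dimensions, with "topological type" read as deformation type. We do not prove that the homeomorphism type of $\tilde X\to X$ alone determines $\rho$.

**Corollary C.** *Let $E=\mathbb C/\mathbb Z[e^{2\pi i/3}]$ and $\mathcal X=[E^3/\mu_3]$. Let $\tilde X$ be the rigid Calabi–Yau threefold resolving $E^3/\mu_3$. Then*
$$\exp\tau(\tilde X)=3^{-16}\big(\Gamma(1/3)/\Gamma(2/3)\big)^{81},$$
*and $\exp\big(\tau(\tilde X)-\tau^{\rm orb}(\mathcal X)\big)$ is transcendental, also in Yoshikawa's normalization. Hence [DY, Problem 9.10] has a negative answer, and the term $\mathsf G$ cannot be dropped.*

For evaluations of other BCOV invariants up to algebraic factors, see [EFM2, §7].

### Method and credit

Invariants of pairs and deformation to the normal cone follow Zhang [Z]. Weighted sums over twisted sectors come from Batyrev [Ba], and sums over commuting pairs from the orbifold elliptic genus [BL]. Arithmetic Riemann–Roch was applied to BCOV invariants in [MR].

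The new steps are an averaging identity for the anomaly, an excision lemma, an exact formula for root stacks, and the evaluation of the $R$-class term.

## 2. Tools

### 2.1 Characteristic classes

On a component $F\subset IM$ of dimension $f$, the bundle $TM$ splits into eigenbundles $T_u$ of the automorphism $h$. We write $\operatorname{Td}$ and $\operatorname{ch}$ for the equivariant classes. Put
$$\Lambda_M=\sum(-1)^p\Omega^p_M,\qquad \xi_M=\sum(-1)^p(p-\tfrac m2)\Omega_M^p,$$
$$\operatorname{Li}(u,s)=\sum_{k\ge1}u^kk^{-s},\qquad O(u,s)=\operatorname{Li}(u,s)-\operatorname{Li}(\bar u,s),\qquad \epsilon_u(x)=\frac1{ue^x-1}-\frac{\delta_{u,1}}x .$$

Serre duality gives $\chi(M,\xi_M)=0$. We have $\operatorname{Td}(TM)\operatorname{ch}(\Lambda_M)=e$. Differentiating $\prod(1-tu^{-1}e^{-x})$ at $t=1$, where $x$ runs over the Chern roots, gives
$$\operatorname{Td}(TM)\operatorname{ch}(\xi_M)=-c_{f-1}(TF)+e\sum_u\Big(\tfrac12O(u,0)\operatorname{rk}T_u+\operatorname{Li}(u,-1)c_1(T_u)\Big)+\cdots\tag{2.1}$$
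The omitted terms have degree greater than $f+1$.

Bismut's additive class $R$ [Bi1] is given by series $R(u,x)=R_0(u)+R_1(u)x+\cdots$ satisfying
$$R(\bar u,-x)=-R(u,x),\qquad R_0(u)=O'(u,0),\qquad R_1(u)=\operatorname{Re}\big(2\operatorname{Li}'(u,-1)+\operatorname{Li}(u,-1)\big).$$
Put
$$R(M)=\int_{IM}\operatorname{Td}(TM)\operatorname{ch}(\xi_M)R(TM),\qquad \hat b(M)=b(M)-R(M).$$

### 2.2 Averaging

Let $\mathsf n$ be a common multiple of the orders of the stabilizers. The group $GL_2(\mathbb Z/\mathsf n)$ acts on $I^2M$ over $M$. It permutes the generating pairs of each group $\langle g,h\rangle$ transitively, and it preserves the decomposition into joint eigenbundles. So in an integral over $I^2M$, a coefficient depending on $(g,h)$ may be replaced by its average over generating pairs.

Let a character of $\langle g,h\rangle$ have order $k$ and values $(u,v)$ on $(g,h)$. Then $(u,v)$ is equidistributed over the $J_2(k)$ pairs of exact order $k$, where $J_t(k)=k^t\prod_{p\mid k}(1-p^{-t})$. Möbius inversion of $\sum_{v^k=1}\operatorname{Li}(v,s)=k^{1-s}\zeta(s)$ gives
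$$\text{average of }\ \delta_{u,1}\operatorname{Li}(v,s)\;=\;\zeta(s)\,J_{1-s}(k)/J_2(k).\tag{2.2}$$
At $s=-1$ this equals $-1/12$ **for every $k$**.

### 2.3 Quoted theorems

On $\lambda(M,E)=\det H^\bullet(M,E)$, the Quillen norm is given by $\log\|\cdot\|_Q^2=\log\|\cdot\|^2_{L^2}-\sum(-1)^qq\,\zeta_q'(0)$. We use the reduced norm
$$q(M,E)=\log\|\cdot\|_Q^2-\int_{IM}\operatorname{Td}(TM)\operatorname{ch}(E)R(TM),$$
extended linearly to rational combinations of bundles.

We have $\sum_p(-1)^p\zeta_{p,q}=0$. So the Hodge decomposition shows that $\hat b(M)$ is $q(M,\xi_M)$, evaluated on a generator determined by the chosen bases.

Put $dd^c=\frac i{2\pi}\partial\bar\partial$. Bott–Chern forms for a change of metric satisfy $-dd^c\tilde\phi=\phi_{\rm new}-\phi_{\rm old}$. The multiplicities in Ma's theorems are absorbed in our stack integrals.

**(A) Anomaly** [Ma1]. A change of Kähler and bundle metrics changes $q(M,E)$ by $\int_{IM}\widetilde{\operatorname{Td}\operatorname{ch}}$. The analogous formula holds for short exact sequences of bundles. We use (A) to define $q$ and $b$ for all Hermitian metrics.

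**(I) Immersion** [Ma1]. Let $D\subset W$ be a smooth divisor, and let $E_1\to E_0$ resolve a bundle $E$ on $D$. Then $q(W,E_0)-q(W,E_1)-q(D,E)$ is an integral over $IW$ plus an integral over $ID$. Both integrands are constructed locally from the metrics. The first vanishes where $E_1\to E_0$ is an isometry.

If $D$ is cut out by a section $s$ of $\mathcal L$, and $E$ is a bundle on $W$, the formula reads (see [BGS, §3])
$$q(W,E)-q(W,E\otimes\mathcal L^{-1})-q(D,E)=\int_{IW\setminus ID}\frac{\operatorname{Td}(TW)}{\operatorname{Td}(\mathcal L)}\operatorname{ch}(E)\log|s|^2+\int_{ID}\Theta\operatorname{ch}(E).\tag{2.3}$$
The form $\Theta$ depends smoothly on the data along $D$. It vanishes if $TW|_D=TD\oplus N$ holomorphically and orthogonally, and $ds:N\to\mathcal L|_D$ is an isometry. These statements persist for Hermitian metrics, since both sides have the same anomaly.

We need one variant. If $TW|_D$ splits in this way and $\nu=\log|ds|^2$ is locally constant, then
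$$\Theta=\nu\,\operatorname{Td}(TD)\,\epsilon_u(c_1(N)),\tag{2.4}$$
where $u$ is the eigenvalue of $h$ on $N$. To see this, multiply the metric of $\mathcal L$ by $e^{t\varphi}$, with $\varphi|_D=\nu$, and differentiate (2.3) using (A) and Poincaré–Lelong. The terms on $ID$ have the factor $\frac d{dx}\log\frac{1-e^{-x}}x$ for $u=1$, and $\frac{u^{-1}e^{-x}}{1-u^{-1}e^{-x}}$ otherwise. Both equal $\epsilon_u(x)$.

**(S) Submersion** [Ma2]. Let $\pi:P\to Y$ be a submersion of Kähler orbifolds, and suppose the $R^k\pi_*E$ are locally free. The values of $\log\|\cdot\|_Q^2$ on $\lambda(P,E)$ and $\lambda(Y,R\pi_*E)$ differ by
$$\int_{IY}\operatorname{Td}(TY)\,T(E)+\int_{IP}\widetilde{\operatorname{Td}}\operatorname{ch}(E).$$
Here $\widetilde{\operatorname{Td}}$ is the Bott–Chern form of $0\to T_\pi\to TP\to\pi^*TY\to0$. The torsion form satisfies $T(\pi^*E'\otimes E)=\operatorname{ch}(E')T(E)$. Its degree zero part is the equivariant analytic torsion of the fibre.

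**(V) Vanishing** [Bi2]. For a Kähler fibration of manifolds, the equivariant torsion form of the relative de Rham complex $\Lambda_\pi$ vanishes modulo $\partial$- and $\bar\partial$-exact forms.

For bundles with compact structure group, the torsion form is a universal Chern–Weil form [BG, §2]. Our groups are products of unitary groups, so testing on products of Grassmannians shows that the universal series vanishes. Hence (V) holds for these bundles over orbifolds too.

**(L) Arithmetic Lefschetz formula** [KR]. Let $M$ be smooth and $\mu_{\mathsf n}$-projective over $\mathbb Z$. Let $E$ be a Hermitian equivariant bundle whose cohomology is free with trivial action. Then the equivariant version of $q(M,E)$, evaluated on an integral generator, equals $-2\,\widehat{\deg}\big(\widehat{\operatorname{Td}}(TM)\,\widehat{\operatorname{ch}}(E)\big)$, computed on the fixed scheme.

**(D) Destackification** [Be], [BR, Theorem B]. Let $\mathcal X$ be an orbifold with generically trivial stabilizers. There is a sequence of blow-ups and root stacks $\mathcal X_k\to\dots\to\mathcal X$ such that $|\mathcal X_k|$ is smooth and projective. Moreover $\mathcal X_k\to|\mathcal X_k|$ is an iterated root stack along the boundary.

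All boundaries have simple normal crossings (snc). The centres are smooth and have normal crossings with them, and roots are taken along boundary components. The construction works in smooth families.

## 3. The invariant of a pair

A *pair* $(\mathcal X,\gamma)$ is an orbifold with a meromorphic section $\gamma$ of $K_{\mathcal X}^d$ whose divisor is $d\sum(a_j-1)D_j$. We require that $\sum D_j$ be snc and that $a_j\ne0$. Put
$$D_J=\bigcap_{j\in J}D_j,\qquad w_J=\prod_{j\in J}(a_j^{-1}-1).$$
Divisors with $a_j=1$ will have no effect. For $j\notin J$,
$$(1-a_j)\,w_J=a_j\,w_{J\cup j}.\tag{3.1}$$

Choose Hermitian metrics on $\mathcal X$ and on the normal bundles $N_j$ of the $D_j$, and put $x_j=c_1(N_j)$. For a component $F\subset I^2\mathcal X$, let $S=\{j: F\text{ maps into }D_j\}$. Let $F_J=F\times_{\mathcal X}D_J$, with top Chern form $e_J$. The $F_J$ make up $I^2D_J$.

The leading coefficient of $\gamma$ along $D_{J\cup S}$ restricts on $F_J$ to a meromorphic section of the $d$-th power of
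$$K_{D_J}\otimes\bigotimes_{j\in J}N_j^{-a_j}\otimes\bigotimes_{j\in S\setminus J}N_j^{1-a_j}.\tag{3.2}$$
Let $\ell_{J,F}$ be $1/d$ times the logarithm of its squared norm.

For $j\in J\setminus S$, let $\beta_{J,j}$ be the Bott–Chern form of $0\to TF_J\to TF_{J\setminus j}\to N_j\to0$ with $dd^c\beta_{J,j}=e_{J\setminus j}-e_Jx_j$. Define
$$\mathcal A=\sum_{F,J}w_J\int_{F_J}\Big(e_J\,\ell_{J,F}+\sum_{j\in J\setminus S}a_j\beta_{J,j}\Big),\tag{3.3}$$
$$\tau(\mathcal X,\gamma)=\sum_Jw_J\,b(ID_J)-\frac{\mathcal A}{12},\qquad \hat\tau(\mathcal X,\gamma)=\sum_Jw_J\,\hat b(ID_J)-\frac{\mathcal A}{12}.$$

**Proposition 3.1.** *The numbers $\tau$ and $\hat\tau$ are independent of all the metrics.*

*Proof.* For $j\in S$ we have $F_J=F_{J\cup j}$. So by (3.1), the factors $N_j$ with $j\in S$ in (3.2) cancel in the weighted sum, and we omit them.

For $j\in J\setminus S$, multiplying the metric of $N_j$ by $e^\varphi$ adds $-a_j\varphi$ to $\ell_{J,F}$ and $e_J\varphi$ to $\beta_{J,j}$. These changes cancel.

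Now change the metric of $\mathcal X$. By Poincaré–Lelong, $\int_{F_J}e_J\ell_{J,F}$ changes by
$$-\int_{F_J}\widetilde{c_1(TD_J)e_J}-\sum_{j\in J\setminus S}a_j\int_{F_J}\tilde e_Jx_j+\sum_{j\notin J\cup S}(1-a_j)\int_{F_{J\cup j}}\tilde e_J .$$
The form $\beta_{J,j}$ changes by $\tilde e_Jx_j-\tilde e_{J\setminus j}$. By (3.1), $\mathcal A$ changes by $-\sum_J w_J\int_{I^2D_J}\widetilde{c_1(TD_J)e}$.

By (A) and (2.1), $b(ID_J)$ changes by the integral over $I^2D_J$ of the Bott–Chern form of
$$e\sum_{u,v}\delta_{u,1}\operatorname{Li}(v,-1)\,c_1(T_{u,v}).$$
Here the $T_{u,v}$ are the joint eigenbundles of $(g,h)$ on $TD_J$. By (2.2), this class may be replaced by $-\frac1{12}c_1(TD_J)e$. So the total change is zero. ∎

For manifolds, $\tau(\mathcal X,\gamma)$ is the invariant $\tau_d$ of [Z, FZ]. For a Calabi–Yau orbifold with normalized $\gamma$, it is $\tau^{\rm orb}$. In general, $\hat\tau(\mathcal X,t\gamma)$ is an affine function of $\log|t|$.

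## 4. Blow-ups and root stacks

Let $Y\subset\mathcal X$ be a connected smooth closed substack of codimension $c$, having normal crossings with $\sum D_j$. Let $N$ be its normal bundle. Assume that
$$a_Y:=c+\sum_{D_j\supset Y}(a_j-1)\ne0 .$$
Below, $K$ runs over sets of indices $k$ with $Y\not\subset D_k$, and $Y_K=Y\cap D_K$.

Let $f:\mathcal X'\to\mathcal X$ be either the blow-up of $Y$ or, if $Y=D_j$, the $r$-th root stack along $Y$. Then $(\mathcal X',f^*\gamma)$ is a pair. The new divisor has exponent $a_Y$ or $ra_Y$, respectively.

Call the components of the stacks $ID_J$ the *sectors* of the pair. In linear local coordinates one sees that each sector $M'$ of $\mathcal X'$ is of one of two kinds:

- *horizontal*: the blow-up or root stack, along $M\times_{\mathcal X}Y$, of a sector $M$ of $\mathcal X$ that does not map into $Y$;
- *vertical*: a projective bundle or a gerbe over a component $Y_0$ of some $IY_K$.

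Pull-back, together with the blow-up and projective bundle decompositions of rational cohomology, transports the integral bases of the $M$ and $Y_0$ to a basis of $H^\bullet(M',\mathbb Q)$. Let $\det_k$ be its determinant relative to an integral basis of $H^k(|M'|)$. Put
$$\operatorname{ind}(M')=\sum_k(-1)^k(k-\dim M')\log|{\det}_k|\in\mathscr L .$$
Using the transported basis adds $\operatorname{ind}(M')$ to $b(M')$. The index vanishes for blow-ups of manifolds. It also vanishes for root stacks, which do not change coarse spaces.

**Theorem 4.1.** *The difference $C(f)=\hat\tau(\mathcal X',f^*\gamma)-\hat\tau(\mathcal X,\gamma)$ lies in $\mathscr L$. For a blow-up,*
$$C(f)=-\sum_{J'}w_{J'}\sum_{M'\subset ID'_{J'}}\operatorname{ind}(M').\tag{4.1}$$
*For a root stack, with $a=a_Y$,*
$$C(f)=\log r\sum_Kw_K\Big\{\sum_{Y_0}\Big(\tfrac12\chi(|Y_0|)-2\,\mathcal S(Y_0,N)\Big)-\frac16\int_{I^2Y_K}\Big(\frac1a+a\delta\Big)e\Big\}.\tag{4.2}$$
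*Here $Y_0$ runs over the components of $IY_K$ on which $g$ acts trivially on $N$. The function $\delta$ is $1$ where both $g$ and $h$ act trivially on $N$, and $0$ elsewhere. With $v$ the eigenvalue of $h$ on $N$,*
$$\mathcal S(Y_0,N)=\int_{IY_0}\operatorname{Td}(TY_0)\operatorname{ch}(\xi_{Y_0})\,\epsilon_v(c_1(N)).$$

The cyclotomic number $\mathcal S$ is rational, since Galois conjugation amounts to the automorphism $h\mapsto h^k$ of $IY_0$.

Let $\mathsf d(f,\gamma)$ be the difference in the theorem, computed with transported bases on $\mathcal X'$. It is unchanged if we alter the basis of a sector $M$ not mapping into $Y$. We must show that $\mathsf d=0$ for a blow-up, and that $\mathsf d$ equals (4.2) for a root stack.

### Reduction to the normal bundle

Let $M$ be an orbifold, and let $M'\to M$ be a blow-up or root stack along a smooth substack $Y$, now possibly disconnected. Put $W=\operatorname{Bl}_{Y\times0}(M\times\mathbb P^1)$. Its fibre at $0$ is $W_0=A+B$, where $A=\operatorname{Bl}_YM$ and $B=\mathbb P(N\oplus\mathcal O)$.

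The strict transform $\mathcal Y\cong Y\times\mathbb P^1$ is disjoint from $A$. Let $f:W'\to W$ be the same operation along $\mathcal Y$, so that $W'_0=A+B'$. Choose a compact neighbourhood $U$ of $\mathcal Y$ disjoint from $A$. Choose Hermitian metrics on $W$ and $W'$ that agree outside a smaller neighbourhood.

**Lemma 4.2 (excision).** *With the induced metrics and transported bases,*
$$\lim_{t\to0}\big(\hat b(W'_t)-\hat b(W_t)\big)=\hat b(B')-\hat b(B).$$

*Proof.* Fix $p$. Let $V=\Omega^p_{W/\mathbb P^1}(\log W_0)$, and define $V'$ likewise.

For a root stack, $V=Rf_*V'$. For a blow-up, restriction to $\mathcal Y$ and to the exceptional divisor identifies the cone of $V\to Rf_*V'$ with $\mathcal C\boxtimes\mathcal O_{\mathbb P^1}$. Here $\mathcal C$ is the cone of $\Omega^p_Y\to R\pi_*\Omega^p_{\mathbb P(N)}$. This is the blow-up triangle for Hodge sheaves [GN, §3], which can be checked in local coordinates. Put $\mathcal C=0$ in the root case.

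Hence all the lines
$$\lambda(W'_t,\Omega^p)\otimes\lambda(W_t,\Omega^p)^{-1},\qquad \lambda(B',V')\otimes\lambda(B,V)^{-1},\qquad\lambda(B',\Omega^p)\otimes\lambda(B,\Omega^p)^{-1}$$
are identified with $\lambda(Y,\mathcal C)$. The identifications are compatible with the exact sequences used below.

The exceptional classes of a transported basis restrict on $\mathbb P(N)$ to $\pm c_1(\mathcal O(1))^iy$, with $y$ in the basis for $Y$. So the generator to be used is the same for $W_t$ and for $B$. It suffices to show that the reduced norms on $\lambda(Y,\mathcal C)$ converge.

Give $V$ and $V'$ metrics that are the induced ones over $U$ and agree outside $U$. By (A), this does not alter the difference $q(W'_t,\Omega^p)-q(W_t,\Omega^p)$.

Apply (2.3) to $W_t\subset W$ and $W'_t\subset W'$, with $\mathcal L$ pulled back from $\mathcal O_{\mathbb P^1}(1)$, and subtract. The integrands cancel outside $U$. We obtain
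$$q(W_t',V')-q(W_t,V)=Q-I(t),$$
where
$$Q=q(W',V')-q(W',V'(-1))-q(W,V)+q(W,V(-1)).$$
The term $I(t)$ consists of cut-off integrals over $U$ and $f^{-1}U$. There the projections to $\mathbb P^1$ are submersions, so $I(t)$ is continuous at $0$.

Give $\mathcal O(A)$ a metric whose canonical section has norm $1$ near $U$. Apply (2.3) to $B$ with the bundle $V$, and to $A$ with the bundle $V(-B)$. Do the same on $W'$ and subtract. All the terms for $A$ cancel, leaving
$$q(B',V')-q(B,V)=Q-I(0).$$

Finally, apply (I) to $0\to\Omega^p_B\to V|_B\to\Omega^{p-1}_{A\cap B}\to0$ and to its analogue on $B'$. The integrands vanish over $U$ and agree elsewhere. So the last difference equals $q(B',\Omega^p)-q(B,\Omega^p)$. ∎

Return to the pair, and form $W$ for $M=\mathcal X$. If $z$ denotes coordinates normal to $Y$, then $z/t$ are coordinates on $W\setminus A$. So $\gamma_t=t^{-da_Y}\gamma$ extends to a relative form on $W\setminus A$ near $t=0$, with relative snc divisor.

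Its limit $\gamma_0$ is monomial along the fibres of $N$. Thus $(B,\gamma_0)$ is a pair, with exponent $-a_Y$ at infinity. Let $f_B:B'\to B$ be the induced modification.

**Proposition 4.3.** $\mathsf d(f,\gamma)=\mathsf d(f_B,\gamma_0)$.

*Proof.* Compute $\mathsf d(f,\gamma_t)$ with the metrics induced on $W_t$ and $W'_t$, and let $t\to0$.

Lemma 4.2 applies to each horizontal sector. The sectors lying over $Y$ are the same for $\mathcal X$ and $B$, and their metrics converge. The sectors of $B$ at infinity cancel against those of $B'$.

The integrands of $\mathcal A$ for $W_t$ and $W'_t$ cancel outside $U$. Over $U$ they form smooth families, apart from logarithms of equations of relatively smooth divisors. So their integrals converge.

Hence $\mathsf d(f,\gamma_t)\to\mathsf d(f_B,\gamma_0)$. The left side is affine in $\log|t|$, so it is constant. ∎

## 5. The linear models

Suppose first that $N=N_0\oplus\bigoplus_{D_j\supset Y}N_j$ holomorphically. This is automatic in the root case. Choose metrics on the summands.

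Then $B$ and $B'$ are bundles $\pi:P\to Y$ whose structure group is a product of unitary groups. The fibre $Z$ is $\mathbb P^c$, or $\operatorname{Bl}_0\mathbb P^c$, or the *teardrop* $\sqrt[r]{(\mathbb P^1,0)}$. It carries the form $\big(\prod z_i^{a_i}dz_i/z_i\big)^d$, with $a_i=1$ in the directions of $N_0$.

From now on $J$ indexes the strata $Z_J$ of the fibre. A sector of $P$ of weight $w_Kw_J$ is a bundle over a component $Y_0\subset IY_K$, with fibre a component of $Z_J^g$. Commuting $g,h$ may be conjugated into the diagonal torus. For the teardrop, fixed loci include all lifts of $g$ and $h$ at the origin, each with mass $1/r$.

We have
$$\sum_Jw_J\,\chi(|Z_J^g|)=\sum_Jw_J\int_{Z_J^{g,h}}e=0.\tag{5.1}$$
Indeed, for smooth $Z$ both sums equal the sum of $\prod a_j^{-1}$ over the torus-fixed points. For $\mathbb P^c$ this is $\sum_{i=0}^ca_i/\prod_{i=0}^ca_i$, which vanishes because $a_0=-a_Y$. For the blow-up, the fixed points pair off with factors $a_Y^{-1}$ and $-a_Y^{-1}$. For the teardrop, both sums are $a^{-1}-a^{-1}$.

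Use the Kähler metrics $\omega_\varepsilon=\omega_P+\varepsilon^{-1}\pi^*\omega_Y$. Here $\omega_P$ is the Chern form of the line bundle associated with an invariant positive line bundle on $Z$. As $\varepsilon\to0$, Chern and Bott–Chern forms converge to those of the orthogonal sum $T_\pi\oplus\pi^*TY$ [Z, §1.3].

Moreover, $\ell_{J,F}$ is the sum of a fibre term, a term pulled back from the base, and a uniform $o(1)$. By (5.1), the base terms of $\ell$ and $\beta$ have total coefficient zero. Hence
$$\mathcal A\longrightarrow\sum_Kw_K\int_{I^2Y_K}e\;\mathcal A_{g,h}(Z),\tag{5.2}$$
where $\mathcal A_{g,h}(Z)$ is (3.3) with $F$ running over the components of $Z^{g,h}$.

For a sector $M\to Y_0$, the filtration of $\Omega^p_M$ and (A) give
$$\hat b(M)=q(M,\pi^*\xi_{Y_0}\otimes\Lambda_\pi)+q(M,\pi^*\Lambda_{Y_0}\otimes\xi_\pi)+o(1).\tag{5.3}$$
Here $Y_0$ carries the metric $\varepsilon^{-1}\omega_Y$.

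### 5.1 Smooth fibres

Let $\hat b_h$ denote the $h$-equivariant version of $\hat b$. The element $h$ acts trivially on the cohomology of all the fibres considered.

**Lemma 5.1.** *For $Z=\mathbb P^c$ or $\operatorname{Bl}_0\mathbb P^c$, the number*
$$\hat\tau_{g,h}(Z)=\sum_Jw_J\,\hat b_h(Z^g_J)-\tfrac1{12}\mathcal A_{g,h}(Z)$$
*has average zero over the generating pairs of $\langle g,h\rangle$.*

*Proof.* All strata and fixed loci are unions of projective spaces and their one-point blow-ups, with standard models over $\mathbb Z$. Their Hodge cohomology over $\mathbb Z$ is $\bigoplus(2\pi i)^pH^{2p}(\cdot,\mathbb Z)$. Put
$$\mathcal H=\sum_{F,J}w_J\,\widehat{\deg}\big(\hat e_J\,\hat c_1(TZ_J)\,\big|\,F_J\big).$$
By (L), (2.1) and (2.2), the average of $\sum w_J\hat b_h(Z_J^g)$ is $\mathcal H/6$.

The monomial sections of (3.2) have no vertical zeros or poles over $\mathbb Z$. Omitting the cancelling factors with $j\in S$, we get
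$$\tfrac12\int_{F_J} e_J\ell_{J,F}=\widehat{\deg}\Big(\hat e_J\Big(\hat c_1(TZ_J)+\sum_{j\in J\setminus S}a_j\hat x_j\Big)\Big|F_J\Big)-\sum_{j\notin J\cup S}(1-a_j)\,\widehat{\deg}(\hat e_J\,|\,F_{J\cup j}).$$
Also $\frac12\int_{F_J}\beta_{J,j}=\widehat{\deg}(\hat e_{J\setminus j}-\hat e_J\hat x_j\,|\,F_J)$. By (3.1), $\mathcal A_{g,h}=2\mathcal H$, which proves the lemma. ∎

A *Leray–Hirsch basis* of a sector $M\to Y_0$ consists of the products of a basis for $Y_0$ with algebraic classes restricting to an integral basis of the fibre.

**Proposition 5.2.** *Let $P$ be $B$ or its blow-up along $Y$, with $N$ not necessarily split. With Leray–Hirsch bases, $\hat\tau(P,\gamma_0)=0$.*

*Proof.* Suppose that $N$ is split. Let $M\to Y_0$ be a sector with fibre $Z_0$, and apply (S) to both terms of (5.3). The direct images of the $\Omega^p_\pi$ are trivial bundles with constant metrics. The $\widetilde{\operatorname{Td}}$ terms tend to zero.

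In the first term, the torsion form vanishes by (V). The constant metrics contribute a multiple of $\chi(Y_0,\xi_{Y_0})=0$. The class $R(T_\pi)$ enters through $\pi_*(e_\pi R(T_\pi))$, where $e_\pi$ is the relative Euler class of the fixed locus.

By localization, this push-forward is the sum of $R(u,x)$ over all tangent weights at all torus-fixed points of $Z_0$. The weights occur in opposite pairs, at the two ends of each toric curve, so the sum vanishes. The first term is therefore $\chi(Z_0)\hat b(Y_0)+o(1)$.

In the second term, $\operatorname{Td}(TY_0)\operatorname{ch}(\Lambda_{Y_0})=e$ has top degree. So only the degree zero parts of the other factors matter. The class $R(TY_0)$ is multiplied by $\chi(Z_0,\xi_{Z_0})=0$. This term is $\int_{IY_0}e\,\hat b_h(Z_0)+o(1)$.

Sum over the sectors. The terms $\hat b(Y_0)$ cancel by (5.1). Using (5.2), we find
$$\hat\tau(P,\gamma_0)=\sum_Kw_K\int_{I^2Y_K}e\;\hat\tau_{g,h}(Z).$$
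This is zero by §2.2 and Lemma 5.1.

In general, multiply the class of the extension $0\to N_0\to N\to\bigoplus N_j\to0$ by $t\in\mathbb C$. This gives a smooth family of pairs that is split at $t=0$. The other members are isomorphic to $(P,\gamma_0)$, up to multiplying the form by a power of $t$.

So $\hat\tau$ is affine in $\log|t|$. It is continuous at $0$, because analytic torsion is continuous in smooth Kähler families with constant Hodge numbers. Hence it vanishes identically. ∎

Under a blow-up, Leray–Hirsch bases of $B$ are transported to Leray–Hirsch bases of $B'$. Propositions 4.3 and 5.2 therefore give $\mathsf d=0$, which proves (4.1).

### 5.2 The teardrop

Now $N$ is a line bundle. Use on $B'$ the pull-backs of Leray–Hirsch bases of $B$. By Proposition 5.2, $\mathsf d=\hat\tau(B',\gamma_0)$. Call this number $\mathsf d(N,a)$. Let $z=y^r$ be the fibre coordinate.

*The torsion terms.* If $g$ acts nontrivially on $N$, all sectors over $Y_0$ have coarse space $|Y_0|$, and their total weight is $0$. If $g$ acts trivially, there is a teardrop bundle $M\to Y_0$ of weight $w_K$. The other sectors over $Y_0$ then have total weight $-2w_K$.

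The Euler field $s=z\partial_z=r^{-1}y\partial_y$ is a section of $T_\pi$ on $M$. It vanishes along the section at infinity, where $\nu=0$. It also vanishes along the $\mu_r$-gerbe over the zero section, where $\nu=-2\log r$. Both loci are fixed by an isometric circle action, so $TM$ splits along them.

Apply (2.3) and (2.4) with $E=\pi^*\xi_{Y_0}$. The integral of $\log|s|^2$ tends to zero, because the form multiplying it converges to a pull-back from the base.

The isomorphism of determinant lines in (2.3) differs from the one given by our bases by a constant raised to the power $\chi(Y_0,\xi_{Y_0})=0$. Finally,
$$\frac1r\sum_{u^r=v}\epsilon_u(x/r)=\epsilon_v(x).$$
So the first term of (5.3) is $2\hat b(Y_0)-2\log r\cdot\mathcal S(Y_0,N)+o(1)$.

By (S), as in Proposition 5.2, the second term tends to the integral over $IY_0$ of $e$ times a function of $v$ alone. The terms $\hat b(Y_0)$ cancel in the sum over the sectors.

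*The term $\mathcal A$.* On the fibre put $x=\log|z|^2$ and $\phi(x)=\log|dz/z|^2$. Then $e=dd^c\phi$, and
$$\phi=-x/r+c_0+o(1)\quad(x\to-\infty),\qquad \phi=x+c_\infty+o(1)\quad(x\to+\infty).$$
With the induced normal metrics, the forms $\beta$ vanish. Since $z^a\,dz/z=r\,y^{ra}\,dy/y$, the values of $\ell$ at the two poles are
$$\ell_0=2\log r+ra(c_0-2\log r),\qquad\ell_\infty=-ac_\infty .$$

Count the $r^2$ lifts of $(g,h)$ at the origin, each with mass $1/r$. This gives
$$\mathcal A_{g,h}=\frac{\ell_0-\ell_\infty}a+\delta\Big(\int e\,(\phi+ax)-\frac{\ell_0}r-\ell_\infty\Big).$$
Also $\int e\,x=[x\phi'-\phi]_{-\infty}^{\infty}=c_0-c_\infty$. Therefore
$$\mathcal A_{g,h}=2\log r\,(a^{-1}+a\delta)+(\text{a term independent of }a).$$

*Conclusion.* We have shown that
$$\mathsf d(N,a)=\Xi-\log r\sum_Kw_K\Big\{2\sum_{Y_0}\mathcal S(Y_0,N)+\frac16\int_{I^2Y_K}\Big(\frac1a+a\delta\Big)e\Big\}.\tag{5.4}$$
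Here $\Xi=\sum_K w_K\int_{I^2Y_K}\alpha\,e$. The function $\alpha$ depends only on $r$, the fixed fibre metric, and the eigenvalues of $g,h$ on $N$.

Replace $(N,a)$ by $(N^{-1},-a)$. The involution $(g,h)\mapsto(g^{-1},h^{-1})$ shows that $\Xi$ is unchanged. The rest of (5.4) changes sign, because $\epsilon_{\bar v}(-x)=-1-\epsilon_v(x)$ and $\chi(Y_0,\xi_{Y_0})=0$.

Let $B''\to B'$ be the $r$-th root stack along the section at infinity. By Proposition 4.3, with pulled-back bases,
$$\hat\tau(B'')=\mathsf d(N,a)+\mathsf d(N^{-1},-a)=2\,\Xi .$$

On the other hand, $B''$ is the projective bundle $\mathbb P(N^{1/r}\oplus\mathcal O)$ over the gerbe of $r$-th roots of $N$. By Proposition 5.2, its invariant vanishes with its own Leray–Hirsch bases.

The hyperplane class of $B$ pulls back to $r$ times that of $B''$. So for the $\mathbb P^1$-bundle over $Y_0$, the change of basis adds
$$\log r\sum_k(-1)^k(k+1-\dim Y_0)\,b_k(Y_0)=\chi(|Y_0|)\log r .$$
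Hence $2\,\Xi=\log r\sum_Kw_K\sum_{Y_0}\chi(|Y_0|)$. This proves (4.2) and Theorem 4.1. ∎

## 6. The Gamma factor

**Proposition 6.1.** *For a Calabi–Yau orbifold, $R(I\mathcal X)+\mathsf G(\mathcal X)\in\mathscr L$.*

*Proof.* Let $(u_j,v_j)$ be the joint eigenvalues of $(g,h)$ on $T\mathcal X$. By (2.1),
$$R(I\mathcal X)=\sum_{F\subset I^2\mathcal X}\int_F\Big(-c_{f-1}(TF)\sum_vR_1(v)c_1(T_{1,v})+\frac e4\,\Phi_1'(0)\Big),\qquad\Phi_1(s)=\Big(\sum_{j:\,u_j=1}O(v_j,s)\Big)^2.$$
By (2.2), the average of $\delta_{u,1}R_1(v)$ lies in $R_1(1)+\mathscr L$. Chern numbers are rational and $c_1(T\mathcal X)=0$. So the first term contributes an element of $\mathscr L$.

For $\theta\in\mathbb Q/\mathbb Z$, put $\eta(\theta,s)=\sum_{0\ne y\equiv\theta}\operatorname{sgn}(y)|y|^{-s}$. Then $\eta(0,s)=0$. For $0<\theta<1$, Lerch's formula gives
$$\eta(\theta,0)=1-2\theta,\qquad\eta'(\theta,0)=\log\frac{\Gamma(\theta)}{\Gamma(1-\theta)}.$$

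Let $H\subset(\mathbb Q/\mathbb Z)^2$ be a finite subgroup, with preimage $\tilde H\subset\mathbb Q^2$. The lattice dual to $\tilde H$ is $|H|\cdot\{(y,-x):(x,y)\in\tilde H\}$. Orthogonality of characters gives, for $\operatorname{Re}s>1$ and hence for all $s$,
$$\sum_{(x,y)\in H}O(e^{2\pi ix},s)\,O(e^{2\pi iy},s)=-|H|^{1-2s}\sum_{(x,y)\in H}\eta(x,s)\,\eta(y,s).\tag{6.1}$$

Write $u_j=e^{2\pi i\theta_j}$ and put $\Phi_2(s)=-\big(\sum_j\eta(\theta_j,s)\big)^2$. Let $G$ be any finite diagonal group. Expand both squares and sum over $(g,h)\in G^2$.

For the $(j,k)$ term, apply (6.1) to the image $H$ of $G$ under the $j$-th and $k$-th characters. It shows that the sum for $\Phi_1$ is $|H|^{-2s}$ times the sum for $\Phi_2$. Since $\eta(\theta,0)$ is rational,
$$\sum_{G^2}\Phi_1'(0)\equiv\sum_{G^2}\Phi_2'(0)\pmod{\mathscr L}.$$

By Möbius inversion over the subgroups of $G$, the same holds for sums over generating pairs. By §2.2, we may therefore replace $\Phi_1$ by $\Phi_2$ modulo $\mathscr L$. The function $\Phi_2$ does not depend on $h$, so
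$$\frac14\int_{I^2\mathcal X}e\,\Phi_2'(0)=\frac14\sum_{M\subset I\mathcal X}\chi(|M|)\,\Phi_2'(0)=-\mathsf G(\mathcal X).\qquad∎$$

## 7. Proof of Theorem A and Corollary B

**Crepant invariance.** Let $(X,\Delta)$ be a klt Calabi–Yau pair with normalized form $\gamma$. Let $\tilde X$ be a log resolution. Define
$$\tau(X,\Delta)=\hat\tau(\tilde X,\gamma).$$

By embedded resolution and weak factorization [AKMW], any two smooth projective models on which $\gamma$ has snc divisor are connected by blow-ups and blow-downs as in §4. All exponents are positive by the klt condition, and all indices vanish. By (4.1), $\tau(X,\Delta)$ is well defined and invariant under crepant birational maps.

**Agreement with [FZ] when $\Delta=0$.** Put $\kappa=-R_1(1)$. For a manifold $M$ of dimension $m$, we have $R(M)=\kappa\int_Mc_1c_{m-1}$. Lemma 5.1 then shows that the constants of [FZ] are $\tau(\mathbb{CP}^1)=2\kappa$ and $\tau(\mathbb{CP}^2)=6\kappa$. Their definition becomes
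$$\tau^{\rm FZ}(X)=\tau(\tilde X,\gamma)+\kappa\Big(\Psi(X)-\sum_Jw_J\Psi(D_J)\Big),\qquad\Psi=\chi'+\tfrac32\chi''.$$

For a space of dimension $m$ with (stringy) Poincaré function $P$, put $Q(y)=e^{-my}P(-e^y)$. Then $\chi'=mQ(0)$ and $\chi''=Q''(0)-mQ(0)$. By the definition of the stringy function,
$$Q_X(y)=\sum_JQ_{D_J}(y)\prod_{j\in J}\frac{\sinh((1-a_j)y)}{\sinh(a_jy)} .$$
Expanding to second order gives
$$\Psi(X)-\sum_J w_J\Psi(D_J)=-\sum_Jw_J\chi(D_J)\sum_{j\in J}a_j .$$

On the other hand, $c_1(D_J)=\sum_{j\notin J}(1-a_j)[D_j]-\sum_{j\in J}a_j[D_j]$. The Whitney formula and (3.1) give
$$\sum_Jw_J\int_{D_J}c_1c_{\dim D_J-1}=\sum_Jw_J\chi(D_J)\sum_{j\in J}a_j .$$
Thus $\tau^{\rm FZ}(X)=\tau(\tilde X,\gamma)-\sum_Jw_JR(D_J)=\hat\tau(\tilde X,\gamma)$.

**The McKay formula.** Metric independence of $\tau^{\rm orb}$ is Proposition 3.1. By (D), there is a chain of blow-ups and root stacks
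$$\mathcal X\xleftarrow{f_1}\cdots\xleftarrow{f_k}\mathcal X_k\xrightarrow{f_{k+1}}\cdots\xrightarrow{f_l}\tilde X,$$
where $\tilde X$ is a smooth projective variety. All exponents are positive.

We have $\hat\tau(\mathcal X,\gamma)=\tau^{\rm orb}(\mathcal X)-R(I\mathcal X)$. So Theorem 4.1 gives the boxed formula with
$$\rho(\mathcal X)=-\big(R(I\mathcal X)+\mathsf G(\mathcal X)\big)+\sum_{i\le k}C(f_i)-\sum_{i>k}C(f_i).\tag{7.1}$$
This lies in $\mathscr L$ by Theorem 4.1 and Proposition 6.1. For a manifold the chain is empty, and $\mathsf G=\rho=0$.

In a family, apply (D) over the base. All stages, centres and sectors are then smooth and proper over the base. By Ehresmann's theorem, their isotropy data, Chern numbers and lattice indices are locally constant. So $\mathsf G$ and $\rho$ are constant. This proves Theorem A.

A crepant resolution satisfies $\tau(\tilde X)=\tau(X)$, which gives Corollary B. ∎

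*A check.* Let $T$ be an abelian surface. Direct computation with Ricci-flat metrics gives $\hat\tau=0$ both for $[T/\pm1]$ and for its Kummer surface. The blow-up indices vanish. Each $(-2)$-curve has $a=1$, $r=2$ and $\mathcal S=1/6$. So (4.2) gives $(1-\frac13-\frac23)\log2=0$, as required.

## 8. Proof of Corollary C

Blow up the 27 orbifold points to get $f_1:\mathcal X'\to\mathcal X$. Then $f_2:\mathcal X'\to\tilde X$ is the cube root stack along 27 planes $E_i$ with normal bundle $\mathcal O(-3)$.

Give each factor $E$ the flat metric of volume $1$, so that $\mathcal X$ has volume $1/3$. On $\mathcal X$, use the basis $1$ of $H^0$, a basis of $\operatorname{NS}(E^3)$ in $H^2$, and the Poincaré dual bases of $H^4$ and $H^6$. We use the same bases when computing the index. The groups $H^1$ and $H^5$ vanish, and $H^3$ has weight zero in $b$.

**The orbifold.** The torsion part of $b(\mathcal X)$ vanishes. Indeed $\sum(-1)^pp\binom3p=0$, and $\mu_3$ permutes the nonzero Fourier modes freely.

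The lattice $\operatorname{NS}(E^3)$ consists of the Hermitian $3\times3$ matrices $H$ over the Eisenstein integers. The form $\operatorname{tr}H^2$ has discriminant $27$. So $G_0=3^{-1}$ and $G_2=3^{3-9}$, and
$$b(\mathcal X)=-3\log G_0-\log G_2=9\log3 .$$
Also $\int_{I^2\mathcal X}e=72$ and $|\gamma|^2=3$, so $\mathcal A/12=6\log3$.

Let $L(s)$ be the Dirichlet $L$-function of conductor $3$. Then $O(e^{2\pi i/3},s)=i\sqrt3\,L(s)$ and $L(0)=1/3$. Put $\mathsf g=\log\big(\Gamma(1/3)/\Gamma(2/3)\big)$, so that $L'(0)=\mathsf g-\frac13\log3$. We get $R(I\mathcal X)=-81L'(0)$, and hence
$$\hat\tau(\mathcal X,\gamma)=81\,\mathsf g-24\log3 .$$

**The blow-up.** The manifold $\tilde X$ is simply connected. The complement $U$ of the $E_i$ has fundamental group $\mathbb Z[e^{2\pi i/3}]^3\rtimes\mu_3$, whose abelianization has order $3^4$. So $H^2(U,\mathbb Z)=H^2(\tilde X,\mathbb Z)/\bigoplus\mathbb ZE_i$ has torsion of order $3^4$. Its free quotient is $\operatorname{NS}(E^3)$, since that lattice is generated by invariant divisors.

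The exceptional classes of $f_1$ are the $E_i/3$. Hence $|\det_2|=3^{4-27}$. Since $(E_i/3)^3=1/3$, Poincaré duality gives $|\det_2\det_4|=3^{-27}$, so $|\det_4|=3^{-4}$. The other sectors have index zero. Thus $C(f_1)=-19\log3$.

**The roots.** Each plane has $a=1$, $\chi=3$ and $\mathcal S=3/4$. By (4.2), it contributes $(\frac32-\frac32-1)\log3$. So $C(f_2)=-27\log3$.

Altogether,
$$\tau(\tilde X)=81\,\mathsf g+(-24-19+27)\log3=81\,\mathsf g-16\log3 .$$

Finally, $\mathsf G(\mathcal X)=81\,\mathsf g$ and $e^{\mathsf g}=\sqrt3\,\Gamma(1/3)^2/(2\pi)$. The numbers $\Gamma(1/3)$ and $\pi$ are algebraically independent [Ch]. So $\exp(\mathsf G(\mathcal X)+x)$ is transcendental for every $x\in\mathscr L+\mathbb Q\log\pi$. Since $\mathcal X$ and $\tilde X$ are birational Calabi–Yau orbifolds, the corollary follows. ∎
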